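\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fo}{\mathfrak o}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\CS}{\mathrm{CS}}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}

\title{Instanton homology for all simple structure groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

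\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Instanton homology was introduced by Floer \cite{Floer} as the Morse homology of the Chern--Simons functional on the space of $\SU(2)$ connections modulo gauge. This space is singular at the reducible connections, and in higher rank the construction has depended on arranging that no flat connection is reducible. In \cite{KM-knot}, Kronheimer and Mrowka developed the analysis of singular instantons for every compact, simple, simply connected group $G$, but they could exclude reducibles, and so define Floer groups, only for $\SU(N)$. In section 1.3 of that paper they propose a remedy, which is to do Morse theory on the \emph{based} configuration space. One divides only by the gauge transformations that are trivial at a point $y$, lying on or off the knot, and the action is then free for every $G$. They also identify what stands in the way: instantons may bubble at $y$. In this paper we remove that obstacle and construct the groups.

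Fix such a group $G$, with dual Coxeter number $h$. Choose a Levi subgroup $G_\Phi$, and let $\Phi\in\fg$ be the corresponding \emph{monotone} element of \cite{KM-knot}. It is dual, under the Killing form, to the sum of the positive roots that are not roots of $G_\Phi$. The element $\sigma=\exp(-2\pi\Phi)$ has finite order and its centralizer is $G_\Phi$. Let $Y$ be a closed, connected, oriented $3$-manifold, $K\subset Y$ an oriented link (possibly empty), and $y\in Y$ a basepoint. We set
\[
 G_y=\begin{cases}G,& y\notin K,\\ G_\Phi,& y\in K.\end{cases}
\]
Let $R$ be the space of homomorphisms $\pi_1(Y\setminus K)\to G$ that send all meridians to conjugates of $\sigma$. When $y\in K$, we require the meridian at $y$ to go to $\sigma$ itself. The group $G_y$ acts on $R$ by conjugation. By a \emph{cobordism} we mean a connected, oriented cobordism of pairs $(W,S)$, with $S$ oriented, together with an embedded path $\gamma$ that joins the basepoints and is either contained in $S$ or disjoint from it.

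\begin{theorem}\label{thm:main}
The Chern--Simons functional on the based configuration space has a Floer homology group $\tilde I_G(Y,K,y)$. It is finitely generated over $\Z$, and it is an invariant of $(Y,K,y)$. Every cobordism induces a homomorphism, well-defined up to sign, and these homomorphisms are functorial. If all flat connections are non-degenerate, there is a spectral sequence from $H_*(R;\fo)$ to $\tilde I_G(Y,K,y)$, where $\fo$ is a local system with fiber $\Z$.
\end{theorem}

No hypothesis is made on the homology of $Y$, $W$ or $S$. The group is relatively graded by $\Z/d$ for an even integer $d$, which is $4h$ when $K$ is empty. The spectral sequence refers to the periodic $\Z$-graded lift, and has one copy of $H_*(R;\fo)$ for each period. There is also an equivariant theory.

\begin{theorem}\label{thm:equivariant}
There is an equivariant instanton cohomology group $I_G^*(Y,K,y)$, which is a finitely generated module over $H^*(BG_y;\Z)$. It is an invariant of $(Y,K,y)$, and is contravariantly functorial, up to sign, for all cobordisms. If all flat connections are non-degenerate, there is a spectral sequence from $H^*_{G_y}(R;\fo)$ to $I_G^*(Y,K,y)$.
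\end{theorem}

\begin{theorem}\label{thm:rank}
Let $Y$ be a rational homology sphere and let $K$ be empty. Then the Euler characteristic of $\tilde I_G(Y)$, up to sign, and the rank of $I_G^*(Y)\otimes\Q$ over $H^*(BG;\Q)$ are both equal to $|H_1(Y;\Z)|^{\rk G}$.
\end{theorem}

For groups of rank one, theories of this sort were constructed by Austin and Braam \cite{AB}, Donaldson \cite[section 7.3]{Donaldson}, Miller Eismeier \cite{ME} and Daemi and Miller Eismeier \cite{DME}, and for knots by Daemi and Scaduto \cite{DS}. These constructions restrict the topology of $(Y,K)$. They rest on the fact that there are very few types of reducible, and on working in dimensions low enough to limit bubbling. In higher rank, the Floer groups of \cite{KM-knot,DX,DIS} use admissible bundles, obtained for a general $Y$ by a connected sum with $T^3$. In the presence of reducibles, Bai and Zhang \cite{BZ} have constructed the $\SU(N)$ Casson invariants. We do not attempt here to compare our groups with the earlier ones in the cases where both are defined.

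The proof has three ingredients. First, a frame at $y$ is carried along the line $\R\times y$ by parallel transport, and it jumps when a bubble forms on that line. The group $G$ may be much too large for us to allow an arbitrary jump. We show that a bubble which lowers the index by $n$ can only produce a jump in a subset of $G_y$ of dimension at most $n-3$. So bubbling keeps codimension at least $2$. Second, we obtain transversality at reducible instantons from perturbations that depend on the frame. These are not gradients, but they are switched on only where the trajectory has energy, and so they leave the action non-negative. Third, the sign of the action and the index formula together bound the order of all our maps with respect to a filtration, as in \cite[section 2]{KM-filt}. This is what allows us to pass to the Borel construction and obtain a finitely generated module.

Section~\ref{sec:background} lists the standard results that we need. The bound on jumps is proved in section~\ref{sec:bubble}. Sections~\ref{sec:rest} to~\ref{sec:transverse} construct a Floer complex for each free $G_y$-manifold, and section~\ref{sec:cobordism} treats cobordisms. The filtration and the Borel construction occupy section~\ref{sec:borel}. We deduce the theorems in section~\ref{sec:proofs} and end with some examples.

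\section{Singular connections}\label{sec:background}

Choose $\nu$ so that $\nu\Phi$ lies in the integer lattice. We regard $(Y,K)$ and $(W,S)$ as orbifolds with cone angle $2\pi/\nu$. A \emph{connection} is a connection in an orbifold $G$-bundle on whose fibers the generator of the local group acts by a conjugate of $\sigma$. There is one such bundle on $(Y,K)$. In dimension four we allow all of them. We fix $p>4$, and take four-dimensional connections to be locally of class $L^p_1$, and so continuous. The metric on $Y$ is chosen to be Euclidean near $y$, in the orbifold chart.

The \emph{action} $\kappa$ of a connection is its Chern--Weil integral, normalized to be $1$ for the basic instanton on $S^4$. We scale the inner product so that anti-self-dual connections on $\R\times Y$ are downward gradient lines of $\CS$, along which $\CS$ drops by $\kappa$.

A \emph{cylinder function} has the form
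\[
 B\longmapsto\int_{D^2}k_z\bigl(\Hol_z(B)\bigr)\,d^2z .
\]
Here $\Hol_z(B)\in G^l$ is the holonomy around the cores $S^1\times z$ of $l$ immersed solid tori with a common base disk, which avoid $K$ and $y$. The $k_z$ form a smooth, compactly supported family of conjugation-invariant functions. The gradient of a cylinder function is a smooth, bounded map from $C^0$ to $C^0$. We write $\cL=\CS+f$, where $f$ is a finite sum of cylinder functions. A critical point $B$ of $\cL$ is \emph{non-degenerate} if the Hessian is invertible on the Coulomb slice $\ker d_B^*$. Its stabilizer $\Gamma_B$ is arbitrary; we regard it as a subgroup of $G_y$ by evaluation at $y$.

Let $A$ be a connection on a cylinder or cobordism with non-degenerate limits $B_\pm$. Consider its deformation complex on spaces of sections that decay with a small exponential weight $\delta$. We write $i(A)$ for the index minus $\dim\Gamma_{B_+}$, and $\lambda(A)$ for the determinant line tensored with $(\det\Lie\Gamma_{B_+})^{-1}$. With these corrections, $i$ is additive and $\lambda$ is multiplicative under concatenation, and both are trivial for a constant path.

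We shall use the following standard results. For (A), (B) and (D) see \cite[sections 2 and 3]{KM-knot}. For (C) see \cite[chapter 4]{Donaldson}, \cite{MMR} and \cite[section 18]{KM-book}.

\begin{itemize}
\item[(A)] \emph{Monotonicity.} If two connections on the same orbifold have the same limits (or the orbifold is closed), then their indices differ by $4h$ times the difference of their actions. This difference of indices is even. In particular the periods of $\cL$ form a group $(d/4h)\Z$ with $d$ even.

\item[(B)] \emph{Uhlenbeck compactness.} Suppose that a sequence of connections has locally bounded energy and that $F^+$ is uniformly bounded. Then a subsequence converges, after gauge transformations, uniformly and weakly in $L^p_1$ on compact subsets of the complement of a discrete set. The limit extends across this set, and the Chern--Weil forms converge as measures, with a mass at each bubble point. Each mass is the action of a bundle on $S^4$ or $S^4/(\Z/\nu)$, and is at least the action of some non-flat instanton there.

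\item[(C)] \emph{Non-degenerate critical points.} If all critical points are non-degenerate, then gradient lines of finite energy converge exponentially. Solutions on $[-T,T]\times Y$ that stay near a critical point $B$ have a Coulomb gauge, unique up to $\Gamma_B$. In this gauge they are parametrized, $\Gamma_B$-equivariantly, by their stable component at $-T$ and their unstable component at $T$. They differ from $B$ by $O(e^{-\delta(T-|t|)})$. As $T\to\infty$ their restrictions to the two ends converge, in $C^1$ as functions of the parameters, to those of half-infinite solutions.

\item[(D)] \emph{Orientations.} After a choice of sign for each critical point, the lines $\lambda(A)$ are oriented, for all topological types at once and compatibly with concatenation. On a cobordism this requires one further overall sign.
\end{itemize}

Irreducibility plays no part in (C), because we have not divided by $\Gamma_B$. Nor does it enter (D), which is proved by excision for the linear operators.

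If action $\kappa$ is lost at a bubble point, we call $n=4h\kappa$ the \emph{weight} of the bubble. It is an integer, by (A) and (B).

\section{Holonomy through a bubble}\label{sec:bubble}

Our local model is $\R^4$ with a line $\ell$ through the origin. If $y\in K$, then all connections in this section are equivariant for $\Z/\nu$, acting by rotations about a plane that contains $\ell$, and we put $s=\sigma$. If $y\notin K$ there is no group, and $s=1$. In both cases $G_y$ is the centralizer of $s$. Actions are always computed on the quotient. For $H\subset G$, write $Z_y(H)$ for the subgroup of $G_y$ that centralizes $H$.

\begin{definition}
For $n\ge3$, let $\mathcal H(n)$ be the set of closed, connected, semisimple subgroups $H\subset G$ (including the trivial one) that are normalized by $s$ and satisfy
\[
 \dim G_y-\dim Z_y(H)\le n-3 .
\]
Let $J(n)\subset G_y$ be the union of the groups $H\cap G_y$ for $H\in\mathcal H(n)$.
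\end{definition}

\begin{lemma}\label{lem:J}
The sets $J(n)$ contain $1$, increase with $n$, are invariant under conjugation by $G_y$, and satisfy $J(n)J(n')\subset J(n+n')$. Furthermore, $J(n)$ is the image of a smooth equivariant map from a compact manifold $P(n)$ whose components have dimension at most $n-3$.
\end{lemma}

\begin{proof}
The first three assertions are immediate. Let $H\in\mathcal H(n)$ and $H'\in\mathcal H(n')$. The closed subgroup that they generate is connected and normalized by $s$. It has no non-trivial homomorphism to a circle, so it is semisimple. Its centralizer in $G_y$ is $Z_y(H)\cap Z_y(H')$, which has codimension at most $n+n'-6$. This proves the fourth assertion.

There are finitely many conjugacy classes of connected semisimple subgroups of $G$ \cite{Richardson}. In the class of $H$, those normalized by $s$ are the fixed points of $s$ on the compact manifold $G/N_G(H)$. The tangent spaces of this fixed set are spanned by $\Lie G_y$, so it is a finite union of $G_y$-orbits. Thus $\mathcal H(n)$ is a finite union of $G_y$-conjugacy classes.

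For one such $H$, put $H_y=H\cap G_y$ and $N=H_y\cdot Z_y(H)$. The two factors have finite intersection, because $H$ has finite center. So the compact manifold $G_y\times_N H_y$, where $N$ acts on $H_y$ by conjugation, has dimension $\dim G_y-\dim Z_y(H)$. It maps onto the union of the conjugates of $H_y$. We take $P(n)$ to be the disjoint union of these manifolds.
\end{proof}

\begin{lemma}\label{lem:holonomy}
Let $A$ be a non-flat instanton on $S^4=\R^4\cup\infty$, of action $n/4h$. Then $n\ge3$, and the closure $H$ of the holonomy group at $\infty$ belongs to $\mathcal H(n)$. In particular, the holonomy around $\ell\cup\infty$ lies in $J(n)$.
\end{lemma}

\begin{proof}
The group $H$ is connected, because $S^4$ is simply connected, and it is normalized by $s$. It is semisimple, because an abelian instanton on $S^4$ is flat.

Let $b^0$, $b^1$, $b^2$ be the dimensions of the cohomology groups of the invariant deformation complex. We have $b^2=0$ by the Weitzenb\"ock formula \cite{AHS}, and $b^0=\dim Z_y(H)$. For the flat connection, the index is $-\dim G_y$. So (A) gives $b^1-b^0=n-\dim G_y$, that is,
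\[
 \dim G_y-\dim Z_y(H)=n-b^1 .
\]
It remains to see that $b^1\ge3$. The dilations, and the translations along a plane containing $\ell$, give a $3$-dimensional space of conformal vector fields $X$ that commute with the local group. Each defines a cocycle $\iota_XF_A$. If this were a coboundary, the flow of $X$ would preserve the measure $|F_A|^2\,d\mathrm{vol}$. But for $X\ne0$ the flow consists of translations or of dilations about a point, and it preserves no non-zero integrable density.

Finally, the circle $\ell\cup\infty$ is fixed by the local group, so its holonomy commutes with $s$.
\end{proof}

It follows from (B) that every bubble has weight at least $3$. We write $\tau_A(a,b)$ for parallel transport along $\ell$ from $a$ to $b$.

\begin{proposition}\label{prop:jump}
Let $A_j$ be anti-self-dual connections near a segment $[a,b]\subset\ell$, converging to $A$ in the sense of \textup{(B)}. Suppose that the only bubble point on the segment is the interior point $0$, and that it has weight $n$. Then, along a subsequence,
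\[
 \tau_{A_j}(a,b)\longrightarrow\tau_A(0,b)\;g\;\tau_A(a,0)
 \qquad\text{for some } g\in J(n).
\]
\end{proposition}

\begin{proof}
We use induction on $n$, and the decay estimate on annuli (\cite{Rade}; see also \cite[section 7.3]{DK}). This provides constants $\epsilon<1/4h$ and $C$ such that an instanton of action at most $\epsilon$ on $r\le|x|\le r'$ satisfies
\begin{equation}\label{eq:decay}
 |F|\le C\bigl(r'^{-2}+r^2|x|^{-4}\bigr)\qquad\text{for } 2r\le|x|\le r'/2 .
\end{equation}

Fix a ball $D$ about $0$ that contains no other bubble point, and on which $A$ has action less than $\epsilon/2$. Among the balls centered on $\ell$ whose complement in $D$ carries action at most $\epsilon$ for $A_j$, choose one of least radius. Its center $x_j$ and radius $r_j$ tend to zero. Rescale it to be the unit ball. A subsequence of the rescaled connections converges to an instanton $A'$ on $\R^4$, of action $n'/4h$ say, with finitely many bubble points of weights $n_1,n_2,\dots$.

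By \eqref{eq:decay}, the action in the neck $\rho r_j\le|x-x_j|\le\rho^{-1}$ tends to zero as $\rho\to\infty$, uniformly in $j$. Hence $n=n'+\sum n_k$. No bubble point on $\ell$ can have $n_k=n$, for then a smaller ball about that point would have had the required property. So the induction hypothesis applies to each of the bubble points on $\ell$.

In cylindrical coordinates on the neck, \eqref{eq:decay} says that the curvature decays exponentially from both ends. Choose an equivariant trivialization on the middle sphere in which the connection form is small, and extend it by radial parallel transport. Along a subsequence, this trivialization converges at the outer end to a radial gauge for $A$ based at $0$, and at the inner end to a radial gauge for $A'$ based at $\infty$. It therefore identifies these two fibers equivariantly. The line $\ell$ crosses the neck along two radii, where parallel transport is trivial in this gauge. So $\tau_{A_j}(a,b)$ has a limit of the stated form, in which $g$ is the limit of the transport along the rescaled line.

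By induction, $g$ is the holonomy of $A'$ around $\ell\cup\infty$, with an element of $J(n_k)$ inserted at each bubble point on $\ell$. Moving these elements to $\infty$ only conjugates them. The holonomy of $A'$ is either trivial or in $J(n')$, by Lemma~\ref{lem:holonomy}. So $g\in J(n)$, by Lemma~\ref{lem:J}.
\end{proof}

\section{Rest points}\label{sec:rest}

We begin by making the critical orbits non-degenerate. The next lemma is a gauge-theoretic version of Wasserman's density theorem \cite{Wasserman}. For results of this kind when $K$ is empty, see \cite{Herald,BZ}.

\begin{lemma}\label{lem:nondegenerate}
There are arbitrarily small $f$ for which $\cL$ has finitely many critical points modulo gauge, all of them non-degenerate.
\end{lemma}

\begin{proof}
As in \cite[section 3]{KM-knot}, let $\mathcal P$ be a separable Banach space of countable sums of cylinder functions, formed from a dense collection of them. Let $B$ be a critical point for some $f\in\mathcal P$. Write $\Gamma$ for its stabilizer and $E$ for the kernel of the Hessian on the slice.

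Holonomies determine a connection up to gauge, and they also do so infinitesimally. We can therefore choose finitely many loops so that $\Hol(B)\in G^l$ has stabilizer $\Gamma$, and so that the derivative of $\Hol$ maps $E$ injectively to the normal space of the orbit. The same then holds for nearby parallel loops, so the orbits $O_z$ of $\Hol_z(B)$ form a smooth family. This gives two sorts of cylinder function $g$.
\begin{itemize}
\item[(i)] If $b\in E$ is non-zero and $\Gamma$-invariant, we can choose $k_z$ so that $dg_B(b)>0$.
\item[(ii)] If we take $k_z$ to be a bump function of $z$ times the squared distance from $O_z$ (near $O_z$), then $dg_B=0$ and the Hessian of $g$ is positive definite on $E$.
\end{itemize}

By (i), the pairs $(B',f')$ near $(B,f)$, with $B'$ critical and in the $\Gamma$-fixed part of the slice, form a Banach manifold. Its projection to $\mathcal P$ is Fredholm of index zero. This manifold contains, up to gauge, all nearby critical pairs whose stabilizer is conjugate to $\Gamma$. There are only countably many conjugacy classes of closed subgroups, so countably many such charts cover all critical pairs. The critical values of their projections form a meager set.

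Near a regular point of a projection, $B'$ is a smooth function of $f'$. The set of $f'$ for which the full Hessian at $B'$ has a kernel is closed. It has empty interior, because by (ii) there is a direction in which the derivative of the Hessian is positive definite on that kernel. Thus all critical points are non-degenerate for a residual set of $f$. The critical set is compact, so it is then finite and the condition is open. We may therefore take $f$ to be a finite sum.
\end{proof}

Fix such an $f$. Let $M$ be a closed manifold with a free action of $G_y$ and an invariant metric. We use the same letter for the associated fiber over $y$. The gauge group acts freely on pairs $(B,m)$ with $m\in M$. When $M=G_y$, the quotient is the based configuration space.

For one representative $B$ of each critical orbit, choose a Morse--Smale gradient field on the manifold $M/\Gamma_B$, and lift it horizontally to $M$. Choose finitely many loops at $y$ whose holonomies distinguish the critical orbits and have the same stabilizers as they do. (If $y\in K$, the loops begin and end in the orbifold chart.) By extending and averaging, we obtain a gauge-equivariant vector field $w(B,m)$ on $M$, defined for all $B$. It depends smoothly on these holonomies, and equals the chosen downward field when $B$ is critical.

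A \emph{rest point} is a gauge-equivalence class $\fa=[B,m]$ in which $B$ is critical and $m$ lies over a critical point in $M/\Gamma_B$. We write $\mu(\fa)$ for the Morse index of the latter. There are finitely many rest points, and we fix a representative of each.

\section{Trajectories}\label{sec:trajectories}

A \emph{configuration} on $\R\times Y$ is a connection $A$, with slices $B(t)$, together with a section $m(t)$ of the associated $M$-bundle along $\gamma=\R\times y$. The coupling of a Floer equation to a flow on a finite-dimensional manifold is familiar from equivariant symplectic Floer theory \cite{BO,SS}. Framings along a path appear in \cite{DME}.

To accommodate Uhlenbeck limits, we allow a configuration to have finitely many \emph{marks}. A mark consists of a time $t_j$, an integer weight $n_j\ge3$, and a point of $P(n_j)$, with image $g_j\in J(n_j)$. The times are distinct. The section $m$ is continuous except at the marks, where
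\[
 m(t_j^+)=g_j\,m(t_j^-).
\]
To a configuration we associate the signed measure on $\R$
\[
 \cE=-d\cL(B(t))+\sum_j\frac{n_j}{4h}\,\delta_{t_j}.
\]
We call $\kappa=\cE(\R)$ its action.

Our perturbations are built from three kinds of term.
\begin{itemize}
\item A \emph{switch} is a function of $t$ of the form $\psi(e_1(t),\dots,e_l(t))$, where
\[
 e_k(t)=\int\beta_k(t'-t)\,d\cE(t').
\]
The $\beta_k$ are smooth and compactly supported, and $\psi$ is smooth, with bounded derivatives of all orders $\ge0$, and vanishes near the origin. (For earlier perturbations that are non-local in time, see \cite[chapter 5]{Donaldson} and \cite{Froyshov}.)
\item A \emph{basic form} is a $\fg$-valued $1$-form $v(B,m)=\omega\otimes\tau_B\,\xi(m)$. Here $\xi:M\to\fg$ is equivariant, $\omega$ is a $1$-form supported in a small ball that misses $K$ and $y$, and $\tau_B$ is parallel transport along a smooth family of paths from $y$ to the points of the ball.
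\item A \emph{basic field} is a $G_y$-invariant vector field $u$ on $M$.
\end{itemize}
The action on $M$ is free, so $\xi$ and $u$ can take any value at a given point. Thus, at \emph{every} pair $(B,m)$, the basic forms span a dense subspace of the $L^p$ forms and the basic fields span $T_mM$. A countable collection of each suffices.

A \emph{perturbation} is a pair of finite sums $V=\sum\psi_kv_k$ and $U=\sum\psi'_ku_k$, in which the $\psi_k$ and $\psi'_k$ are switches. Our equations are the gauge-invariant equations which read, in temporal gauge,
\begin{equation}\label{eq:flow}
\begin{aligned}
 \dot B&=-\grad\cL(B)+V,\\
 \dot m&=w(B,m)+U .
\end{aligned}
\end{equation}
The first says that $F_A^+$ is equal to a uniformly bounded form, which vanishes near $\gamma$. A \emph{solution} is a configuration, possibly marked, that satisfies \eqref{eq:flow} and converges exponentially to rest points $\fa$ and $\fb$ at $-\infty$ and $+\infty$.

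We call a perturbation \emph{small} if $\sup|V|<1$ and if, for all configurations,
\begin{equation}\label{eq:small}
 \|V(t)\|_{L^2}^2\le\int b(t'-t)\,d|\cE|(t'),
\end{equation}
where $b\ge0$ is some compactly supported function with $\int b<1/10$. Every switch satisfies $\psi^2\le C\sum|e_k|$. So in any finite-dimensional space of perturbations, the small ones form a convex open neighborhood of zero. All perturbations will be small.

\begin{lemma}\label{lem:action}
Every solution satisfies
\[
 \kappa\ge\frac12\Bigl(\int\|\grad\cL\|^2\,dt+\sum_j\frac{n_j}{4h}\Bigr).
\]
If $\kappa=0$, then there are no marks, $B$ is constant, and $m$ is the lift of a gradient line in $M/\Gamma_B$.
\end{lemma}

\begin{proof}
Write $a^2$ for the quantity in parentheses and $v^2$ for $\int\|V\|^2$. Away from the marks,
\[
 d\cE=\bigl(\|\grad\cL\|^2-\langle\grad\cL,V\rangle\bigr)dt .
\]
So $|\cE|(\R)\le a^2+av$ and $\kappa\ge a^2-av$. Integrating \eqref{eq:small} gives $v^2\le(a^2+av)/10$, and hence $v\le a/2$. This proves the inequality. If $\kappa=0$, then $a=v=0$, so $\cE=0$ and all switches vanish.
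\end{proof}

To describe the moduli spaces, we use configurations that converge in $L^p_{1,\delta}$ to the chosen representatives of $\fa$ and $\fb$, modulo gauge transformations that tend to $1$ at both ends. This loses nothing, because the stabilizers act freely on $M$. The equations take values in $L^p_\delta$. When there are marks, we first move the $t_j$ to fixed positions by a smooth family of reparametrizations of $\R$. The equations then depend smoothly on the $t_j$.

For a given solution the switches vanish outside a compact interval. The linearizations of $V$ and $U$ are bounded by $C^0$ norms over a compact set, so they are compact operators. Modulo these, and with the marks held fixed, the linearization of \eqref{eq:flow} is triangular. One diagonal block is the weighted deformation complex of $A$. The other is an ordinary differential operator along $\gamma$. Its decaying solutions near $-\infty$ and $+\infty$ form spaces of dimensions $\mu(\fa)$ and $\dim M-\dim\Gamma_{B_+}-\mu(\fb)$. The linearization is therefore Fredholm, of index $i(A)+\mu(\fa)-\mu(\fb)$. We define the \emph{index} of the solution to be
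\[
 i=i(A)+\mu(\fa)-\mu(\fb)+\sum n_j .
\]

By (A) and additivity, there are real numbers $q(B)$, independent of $M$, such that
\begin{equation}\label{eq:index}
 i=4h\kappa+q(\fa)-q(\fb),\qquad\text{where } q([B,m])=q(B)+\mu([B,m]).
\end{equation}

A solution is \emph{regular} if the linearization is surjective when the marks are also allowed to vary. A mark of weight $n$ contributes one parameter for its time and at most $n-3$ for its jump. Near a regular solution with $r$ marks, the moduli space is therefore a manifold with
\begin{equation}\label{eq:codim}
 \dim\le i-2r ,
\end{equation}
and the dimension is $i$ when $r=0$.

\section{Compactness and gluing}\label{sec:compact}

A \emph{chain} is a finite sequence of solutions, none of them at rest, each of which begins where the previous one ends.

\begin{proposition}\label{prop:compact}
Consider a sequence of non-constant solutions of fixed index, between fixed rest points, for perturbations that converge to a small perturbation in some finite-dimensional space. Then a subsequence converges, modulo translations, to a chain with the same total index and action. The total weight of the marks does not decrease in the limit. If the chain has one member, with the same total weight and the same number of marks, then the convergence is in the topology of the moduli space.
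\end{proposition}

\begin{proof}
By \eqref{eq:index} and Lemma~\ref{lem:action}, there is a bound on $\int\|\grad\cL\|^2$, on the weights and number of the marks, and on $|\cE|(\R)$. Since $F^+$ is bounded, (B) applies on compact sets, and there are finitely many bubble points in all. We mark each time at which there is a bubble, or which is a limit of marked times. Its weight $n$ is the sum of all the weights that arrive there. The measures $\cE$ then converge weakly, so the switches converge.

Between marks, the sections $m$ are uniformly Lipschitz in a parallel frame along $\gamma$. So we may assume that they converge away from the marked times of the limit. Over a short interval about such a time, $m$ changes by parallel transport, by the jumps at the old marks, and by an error bounded by a multiple of the length of the interval. The connections are anti-self-dual for the Euclidean metric near $\gamma$, so Proposition~\ref{prop:jump} describes the limit of the parallel transport. The old jumps can be moved to one end of the interval at the cost of conjugating them. By Lemma~\ref{lem:J}, the limiting section has a jump in $J(n)$.

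At an unmarked time, the slices $B(t)$ converge uniformly and $m(t)$ converges. So $\grad f$, $V$, $w$ and $U$ converge for almost every $t$. Being bounded, they converge locally in $L^p$. Thus the limit satisfies \eqref{eq:flow}, and away from the bubble points the convergence is strong in $L^p_1$.

Outside a bounded number of intervals of bounded length, $|\cE|$ is so small on every unit interval that all the switches vanish. There the first equation is the gradient flow of $\cL$, and by (C) the slices are exponentially close to a critical point $B$. The projection of $m$ to $M/\Gamma_B$ then follows the Morse flow, up to an exponentially small error. So these regions contribute broken gradient lines in $M/\Gamma_B$ to the limit, and no action is lost in them. The same estimates show that each member of the limit converges exponentially to rest points, and they give the last assertion. The indices add up by \eqref{eq:index}.
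\end{proof}

\begin{lemma}\label{lem:glue}
Consider a chain of two regular, unmarked solutions of index $1$. The solutions of index $2$ close to this chain are regular, also for nearby perturbations. Modulo translation they form a single end of the moduli space.
\end{lemma}

\begin{proof}
Let $[B,m_0]$ be the intermediate rest point. On a long neck $[-T,T]\times Y$ the switches vanish, so the first equation does not involve $m$. Its solutions are described by (C), with a residual gauge group $\Gamma_B$.

Given one of these, the equation for $m$ differs from $\dot m=w(B,m)$ by terms of size $O(e^{-\delta(T-|t|)})$. Near $m_0$, the zeros of $w(B,\cdot)$ form the single free orbit $\Gamma_Bm_0$, and this orbit is normally hyperbolic. We remove the residual gauge freedom by requiring $m(0)$ to lie in a slice to the orbit through $m_0$. The solutions $m$ are then parametrized by their stable component at $-T$ and their unstable component at $T$. As $T\to\infty$, their restrictions to the ends converge in $C^1$ to those of the half-infinite solutions with limit $m_0$.

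So the solutions of \eqref{eq:flow} on the neck, modulo gauge, have the same description as at a hyperbolic rest point with trivial stabilizer. The full moduli space is the fiber product of this space with the spaces of solutions on the remaining parts. (We let the parts overlap by more than the range of the switches.) At $T=\infty$ the fiber product is transverse, by hypothesis. The lemma follows from the implicit function theorem, as in \cite[section 19]{KM-book}.
\end{proof}

\section{Transversality and the complex}\label{sec:transverse}

\begin{proposition}\label{prop:transverse}
There is a small perturbation for which all solutions of index at most $2$ are regular. For such a perturbation, no solution of index at most $2$ has a mark, and every solution of index at most $0$ is at rest.
\end{proposition}

\begin{proof}
Translation acts freely on solutions that are not at rest, so a non-empty regular moduli space of these has positive dimension. The second assertion thus follows from the first, by \eqref{eq:codim}.

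Solutions of action zero are regular, by the Morse--Smale condition and the non-degeneracy of $B$. Define the \emph{type} of a solution of positive action to consist of its end-points, its index and its list of weights. There are finitely many types of index at most $2$, by \eqref{eq:index} and Lemma~\ref{lem:action}. Order them by increasing action, then by increasing index, then by decreasing total weight, and then by increasing number of marks. Suppose that $\pi$ is a small perturbation for which all types preceding a given one are regular.

Consider a sequence of irregular solutions of the given type, for perturbations that converge to $\pi$ in a finite-dimensional space. Pass to the limiting chain of Proposition~\ref{prop:compact}. Suppose that it has several members. A member of positive action has either smaller action than the given type or, if all the other members are gradient lines, smaller index. So no member has index $\le0$. There are therefore just two members, both regular, unmarked and of index $1$, and this contradicts Lemma~\ref{lem:glue}. Suppose next that the chain has one member, of a different type. This member is marked and its type is an earlier one, so it does not exist.

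The limit is thus an irregular solution of the given type. It follows that the irregular solutions of this type for $\pi$ form a compact set modulo translation, and that those for nearby perturbations lie close to it. Applied to the earlier types, the same argument shows that their regularity is an open condition.

Let $(\eta,\zeta)$ annihilate the image of the linearization at one of these solutions, the two components corresponding to the two equations. Suppose that it also annihilates every term $(\psi v,0)$ and $(0,\psi u)$. The measure $\cE$ is finite and non-zero, so it is not invariant under any non-trivial translation. The functions $e(t)$ therefore separate the points of $\R$, have no common zero, and tend to $0$ at infinity. By the Stone--Weierstrass theorem, the switches are dense in $C_0(\R)$; and they form an algebra of compactly supported functions. Hence
\[
 \langle\eta(t),v(B(t),m(t))\rangle=0,\qquad \langle\zeta(t),u(m(t))\rangle=0
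\]
for each $v$ and $u$ and almost every $t$. The spanning property of the basic forms and fields gives $\eta=0$ and $\zeta=0$.

By compactness, one finite-dimensional space $\Pi$ of perturbations spans the cokernels at all the irregular solutions. The solutions of the given type over a neighborhood of $\pi$ in $\pi+\Pi$ are then cut out transversely. By Sard's theorem there is a nearby perturbation for which they are all regular, and the earlier types remain so. This completes the induction.
\end{proof}

The triangular form of the linearization identifies its determinant line with
\[
 \lambda(A)\otimes\det T^u_{\fa}\otimes(\det T^u_{\fb})^{-1},
\]
where $T^u$ is the unstable space in $M/\Gamma_B$. Indeed, the ordinary differential operator contributes the last two factors and the factor $(\det\Lie\Gamma_{B_+})^{-1}$ that we have included in $\lambda(A)$. We orient each $T^u_{\fa}$. By (D), the moduli spaces are then oriented compatibly with gluing.

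Let $C_*(Y,K;M)$ be the free abelian group on the rest points, and let $\partial$ count the solutions of index $1$ modulo translation, with signs. By Propositions~\ref{prop:compact} and~\ref{prop:transverse}, this count is finite, and the solutions of index $2$ are compact except for breaking into two solutions of index $1$. So Lemma~\ref{lem:glue} gives $\partial^2=0$. The complex is relatively $\Z/d$-graded, by (A).

\section{Cobordisms}\label{sec:cobordism}

Let $(W,S,\gamma)$ be a cobordism from $(Y,K,y)$ to $(Y',K',y')$, and let $\varphi:M\to M'$ be an equivariant map of free $G_y$-manifolds. Suppose that data as above have been chosen at both ends.

\begin{proposition}\label{prop:cobordism}
There is a chain map
\[
 C(W,\varphi):C_*(Y,K;M)\to C_*(Y',K';M'),
\]
well-defined up to sign and chain homotopy. Up to sign and chain homotopy, these maps respect composition, and the product cobordism with $\varphi=1$ and the same data at both ends gives the identity.
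\end{proposition}

\begin{proof}
Attach cylindrical ends. Extend the cylindrical coordinate to a function $t$ which parametrizes $\gamma$, with the ends given by $|t|\ge1$. Choose a metric that is Euclidean near $\gamma$ and makes $\gamma$ a straight line. Such metrics come from tubular neighborhoods, and any two can be joined by a path.

On the ends, multiply $\grad f$, $V$, $w$ and $U$ by a cut-off function that vanishes for $|t|\le2$ and is $1$ for $|t|\ge3$. Compute the switches from a cut-off of $\cE$ supported in $|t|\ge3$. In the middle, the equations say that $A$ is anti-self-dual and $m$ is parallel. At $t=0$ we apply $\varphi$, so that $m$ takes values in $M$ before this time and in $M'$ after it. Finally we add finitely many \emph{secondary} terms. These are terms $\phi(t)v(B,m)$ in the first equation, with $\phi$ compactly supported in $|t|>1$, and terms $\phi(t)u(m)$ in the second, with $\phi$ compactly supported in $t\ne0$. We require the former to have total $L^2$ norm less than $1$.

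Marks are allowed at all times. Since $\varphi$ commutes with jumps and with parallel transport, a mark can pass through $t=0$ without any effect. To vary the time of a mark we use diffeomorphisms that preserve $S$ and $\gamma$ and reparametrize $t$ on the ends. The action $\kappa$ is the Chern--Weil integral, plus the weights divided by $4h$, plus $f(B_-)-f'(B_+)$.

On $|t|\le3$, the $L^2$ norm of $F^+$ is bounded. On the rest, the computation of Lemma~\ref{lem:action} becomes $v^2\le(a^2+a(v+1))/10$. This gives $v\le a/2+1$, so the action there is at least $a^2/4-4$. Thus $\kappa$ controls the energy and the weights, and
\begin{equation}\label{eq:cobordism}
 \kappa\ge-C,\qquad i=4h\kappa+q(\fa)-q(\fb)+c .
\end{equation}
The constants $C$ and $c$ do not depend on $M$, $M'$, $\varphi$ or the perturbations. Propositions~\ref{prop:compact} and \ref{prop:transverse} and Lemma~\ref{lem:glue} now carry over, for a single set of data or for a path of them. In a family of dimension $e\le1$, we ask for regularity when $i+e\le1$. By \eqref{eq:codim} there are then no marked solutions in this range.

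The only new point is the spanning of the cokernel. If $(\eta,\zeta)$ annihilates the linearization and all secondary terms, then $\zeta=0$, and $\eta$ vanishes on the ends. On a neighborhood of the connected region $|t|\le1$ the first equation is unperturbed, so $d_A^*\eta=0$ there. By unique continuation, $\eta=0$.

Counting solutions of index $0$ now defines $C(W,\varphi)$. The solutions of index $1$ show that it is a chain map. A path of data gives a chain homotopy, by counting solutions of index $-1$. For a composite cobordism, we insert a neck of length $T$ that carries the equations \eqref{eq:flow}. The bounds \eqref{eq:cobordism} hold uniformly in $T$, because \eqref{eq:small} holds on the neck. Lemma~\ref{lem:glue} describes the end $T\to\infty$ of this family. At the other end we turn off the terms in the neck, so that $m$ is parallel between the times at which the two maps are applied. This gives the composition law.

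On a product with the same data at both ends, we may deform the cut-off functions to $1$ and use \eqref{eq:flow} itself. The only solutions of index $0$ are then at rest, and they give the identity.
\end{proof}

On a product cobordism the sign can be fixed canonically, by using the orientations for the cylinder.

\section{The filtration and the Borel construction}\label{sec:borel}

We next let $M$ approximate $EG_y$.

\begin{definition}
A \emph{tower} is a sequence of closed $G_y$-manifolds $M_1\subset M_2\subset\cdots$ with the following property. Each $M_{n+1}$ carries an invariant Morse--Bott function whose minimum is $M_n$ and whose other critical manifolds have index at least $c_n$, where $c_n\to\infty$.
\end{definition}

Embed $G_y$ in $U(r)$, and let $E_n$ be the Stiefel manifold of $r$-frames in $\mathbb C^{r+n}$. These form a free tower $E$. The function on $E_{n+1}$ is the squared norm of the last row, whose maximum has index $2(n+1)$. The quotients $E_n/G_y$, with the trivial action, form a tower $X$ that approximates $BG_y$. A product of towers is a tower.

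\begin{lemma}\label{lem:nested}
For a free tower, the data can be chosen, with $f$ fixed, so that $C_*(Y,K;M_n)$ is a subcomplex of $C_*(Y,K;M_{n+1})$, and so that the new generators have $\mu\ge c_n$. The maps and homotopies of Proposition~\ref{prop:cobordism} can be chosen compatibly with these inclusions, and with the constants in \eqref{eq:cobordism} independent of $n$.
\end{lemma}

\begin{proof}
Extend the Morse function on $M_n/\Gamma_B$ to $M_{n+1}/\Gamma_B$ and add a large multiple of the Morse--Bott function. After a perturbation away from $M_n/\Gamma_B$, we obtain a Morse--Smale field that is tangent to $M_n/\Gamma_B$ and normally attracting at the old critical points. The new critical points have index at least $c_n$. Extend $w$ and the basic fields in $U$ so that they are tangent to $M_n$. Extend the basic forms in $V$, cutting them off near $M_n$ so that the perturbation remains small.

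The flow and the jumps preserve $M_n$ and its complement. A solution that starts at a rest point in $M_n$ remains in $M_n$, because the normal direction is attracting. Its linearization is an extension of the old one by an ordinary differential operator in the normal direction. That operator is attracting at both ends, and so is invertible. These solutions therefore keep their index and remain regular.

Any other solution lies outside $M_n$ at all finite times. For these we can run the proof of Proposition~\ref{prop:transverse} with basic forms and fields supported outside $M_n$. This does not change the equations on $M_n$.

On a cobordism, with $\varphi(M_n)\subset M'_n$, a solution that starts outside $M_n$ may lie in $M'_n$ for $t>0$. So we multiply the new secondary terms by an invariant function of $m(0^-)$ which vanishes on $M_n$. Such a function is unaffected by jumps. The same device works for paths of data. At each stage we keep the total secondary term below a fixed bound in $L^2$, and so the constants are uniform.
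\end{proof}

Let $C^*(Y,K;M)$ be the group of cochains \emph{of finite support} on the union of these complexes. It is not obvious that this group is preserved by the coboundary, for there are infinitely many generators. Here we use the filtration by $q$. The following argument is that of \cite[section 2]{KM-filt}, where the corresponding grading is the quantum grading of an unlink.

\begin{lemma}\label{lem:order}
The coboundary, and the duals of all the maps and homotopies above, increase $q$ by a bounded amount. They therefore preserve cochains of finite support.
\end{lemma}

\begin{proof}
If there is a solution of index $1$ from $\fa$ to $\fb$, then \eqref{eq:index} and Lemma~\ref{lem:action} give
\[
 q(\fa)=q(\fb)+1-4h\kappa\le q(\fb)+1 .
\]
For the maps and homotopies, \eqref{eq:cobordism} gives $q(\fa)\le q(\fb)+4hC-c$. Only finitely many generators have $q$ below a given bound, because $c_n\to\infty$.
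\end{proof}

We define $I_G^*(Y,K,y)$ to be the cohomology of $C^*(Y,K;E)$.

To obtain the module structure, use product data on $E\times X$: the perturbation depends only on the first factor, and the second carries a Morse--Smale flow. A solution is then a pair consisting of a solution for $E$ and a gradient line in $X$. The latter has non-negative index, so the product data are regular in the required range, and
\[
 C^*(Y,K;E\times X)=C^*(Y,K;E)\otimes C^*_{\mathrm{Morse}}(X).
\]
In the same way, a product of maps induces the tensor product of the chain maps. The graph $\Delta:E\to E\times X$ of the quotient map now gives a pairing
\begin{equation}\label{eq:module}
 I_G^*\otimes H^*(BG_y)\longrightarrow I_G^* .
\end{equation}
Its properties follow from the composition law. It is unital because $\Delta$ followed by the projection to $E$ is the identity. It is associative because $(\Delta\times1)\Delta=(1\times\Delta_X)\Delta$, where $\Delta_X$ is the diagonal of $X$. It commutes with the map of a cobordism $W$, with the usual signs, because both composites are the map associated with $(W,\Delta)$.

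To study this module we lift to the infinite cyclic cover on which $\cL$ is real-valued. The lifted complex $\hat C^*$ is $\Z$-graded by $4h\cL+q$, up to an overall shift. The deck transformation $\Lambda$ raises the degree by $d$ and raises $\cL$ by $d/4h$, and
\[
 I_G^*=H(\hat C^*)/(\Lambda-1).
\]

\begin{lemma}\label{lem:graded}
The generators with $\cL\ge a$ span a subcomplex of $\hat C^*$, for each $a$. The action \eqref{eq:module} can be defined compatibly with this filtration. The cohomology of the associated graded complex is the sum, over the lifts of the critical orbits $B$, of the modules $H^*(B\Gamma_B;\fo_B)$. Here $\fo_B$ is a local system with fiber $\Z$, which is trivial if $\Gamma_B$ is connected.
\end{lemma}

\begin{proof}
The first assertion is Lemma~\ref{lem:action}. That lemma also identifies the solutions of action zero with gradient lines in $E/\Gamma_B$. They are counted with their Morse signs, twisted by the action of $\pi_0(\Gamma_B)$ on the line $\lambda$.

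The maps and homotopies that define the module structure use only the product cobordism, with the same $f$ at both ends. For these we do not cut off $\grad f$, and we include a switch as a factor in each secondary term of the first equation, so that \eqref{eq:small} holds throughout. Then Lemma~\ref{lem:action} applies: we have $\kappa\ge0$, with equality only if $B$ is constant.

Transversality can still be achieved. If $\kappa>0$, the switches have no common zero, so they do not restrict the secondary terms. If $\kappa=0$, the first equation is already regular, and we need only perturb the second. The solutions with $\kappa=0$ define the Morse-theoretic pull-back for the map $E/\Gamma_B\to E/\Gamma_B\times X$. This gives the usual action of $H^*(BG_y)$ on $H^*(B\Gamma_B;\fo_B)$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
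Take $M=G_y$, and let $\tilde I_G(Y,K,y)$ be the homology of $C_*(Y,K;G_y)$. The complex is finitely generated. Proposition~\ref{prop:cobordism}, applied to product cobordisms, shows that the homology is independent of the choices. Applied to general cobordisms, it gives functoriality.

If the flat connections are non-degenerate, we take $f=0$. Then $R$ is the disjoint union of the manifolds $M/\Gamma_B$. Filter the $\Z$-graded lift of the complex by $\cL$. The filtration is finite in each degree. As in Lemma~\ref{lem:graded}, the associated graded complex consists of twisted Morse complexes of these manifolds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equivariant}]
Invariance and functoriality follow from Proposition~\ref{prop:cobordism} and Lemmas~\ref{lem:nested} and~\ref{lem:order}. The spectral sequence is that of Lemma~\ref{lem:graded}, with $f=0$. It converges because the filtration is exhaustive and, in each degree, $\cL$ is bounded above.

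It remains to prove finite generation. Let $\mathcal R=H^*(BU(r);\Z)$, a polynomial ring that maps to $H^*(BG_y)$. Each $H^*(B\Gamma_B;\fo_B)$ is finitely generated over $\mathcal R$, by the Serre spectral sequence of $B\Gamma_B\to BU(r)$, whose fiber is a compact manifold.

Let $F\subset\hat C^*$ be the subcomplex where $\cL\ge0$. The quotient $F/\Lambda F$ has a finite filtration, with one term for each critical orbit. So $H(F/\Lambda F)$ is finitely generated over the Noetherian ring $\mathcal R$, by Lemma~\ref{lem:graded}. The same then holds for its submodule $H(F)/\Lambda H(F)$. The grading on $H(F)$ is bounded below and $\Lambda$ has positive degree, so $H(F)$ is finitely generated over $\mathcal R[\Lambda]$. Finally, $H(\hat C^*)=H(F)[\Lambda^{-1}]$, and $I_G^*$ is obtained by setting $\Lambda=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $T\subset G$ be a maximal torus, and put $k=|H_1(Y;\Z)|^{\rk G}$. The fixed points of $T$ in the based configuration space are the $T$-connections. There are $k$ flat ones, and they are non-degenerate among $T$-connections because $b_1(Y)=0$. So for small $f$, the based critical set has exactly $k$ fixed points. An orbit $G/\Gamma_B$ contains $\chi(G/\Gamma_B)$ of them, and hence
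\[
 \sum_B\chi(G/\Gamma_B)=k .
\]

We claim that the orbits with fixed points all lie in degrees of the same parity. Choose a simply connected $4$-manifold $Z$ with boundary $Y$. The map $H^2(Z)\to H^2(Y)$ is onto, so each critical $T$-connection $B$ is the limit of a $T$-connection $A_B$ on $Z$. The deformation complex of $A_B$ splits into a part with coefficients in $\Lie T$ and a part with coefficients in the root spaces. The index of the first is independent of $B$, and the second is complex. Also $\dim\Gamma_B\equiv\rk G$ mod $2$. So $i(A_B)$ mod $2$ is independent of $B$, and the claim follows from (A) and the additivity of $i$. The statement about the Euler characteristic is now immediate.

Let $\mathcal K$ be the field of fractions of $H^*(BG;\Q)$. The group $H^*(B\Gamma_B;\fo_B\otimes\Q)$ lies in even degrees, and its rank is $\chi(G/\Gamma_B)$ by the localization theorem. So $H(F/\Lambda F)\otimes\mathcal K$ has dimension $k$ and lies in one parity, say the even one.

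The long exact sequence shows that $\Lambda$ is injective on the even part of $H(F)\otimes\mathcal K$ and surjective on the odd part. These are finitely generated $\mathcal K[\Lambda]$-modules. So the odd part is torsion and $\Lambda$ acts bijectively on it. The even part then has cokernel of dimension $k$ for $\Lambda$, and no $\Lambda$-torsion, so it has rank $k$. Since $H(F)$ is graded, setting $\Lambda=1$ does not change the rank.
\end{proof}

\section{Examples}

\paragraph{The sphere and the unknot.}
For $S^3$ with no link there is one flat connection, with stabilizer $G$, so $\tilde I_G(S^3)=\Z$. For the unknot, the orbifold fundamental group is finite. There is again one critical orbit, it is non-degenerate, and its stabilizer is $G_\Phi$. The flag manifold $G/G_\Phi$ has cells only in even dimensions, and $d$ is even, so the spectral sequence collapses. Thus
\[
 \tilde I_G(S^3,\text{unknot},y)=
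 \begin{cases}
  H_*(G/G_\Phi;\Z),& y\notin K,\\
  \Z,& y\in K .
 \end{cases}
\]
For example, the Levi subgroups of semisimple type $D_5$ in $E_6$, and of type $E_6$ in $E_7$, give knot homologies whose values on the unknot have ranks $27$ and $56$.

\paragraph{Lens spaces.}
Let $Y$ be a lens space with fundamental group $\Z/n$. All flat connections are non-degenerate. Each stabilizer is the centralizer of one element of $G$, so it is connected and of full rank. The local systems are therefore trivial, and the rational homology of each orbit lies in even degrees. By the parity statement in the proof of Theorem~\ref{thm:rank}, the spectral sequence collapses over $\Q$, and
\[
 \tilde I_G(Y)\otimes\Q\cong H_*\bigl(\Hom(\Z/n,G);\Q\bigr).
\]
This group has dimension $n^{\rk G}$. Every flat connection here is reducible, and the lens space carries no admissible bundle.

\begin{thebibliography}{99}
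\bibitem{AHS} M.~F. Atiyah, N.~J. Hitchin and I.~M. Singer. Self-duality in four-dimensional Riemannian geometry. \emph{Proc. Roy. Soc. London Ser. A} 362 (1978), 425--461.
\bibitem{AB} D.~M. Austin and P.~J. Braam. Equivariant Floer theory and gluing Donaldson polynomials. \emph{Topology} 35 (1996), 167--200.
\bibitem{BZ} S. Bai and B. Zhang. Equivariant Cerf theory and perturbative $\SU(n)$ Casson invariants. arXiv:2009.01118.
\bibitem{BO} F. Bourgeois and A. Oancea. Fredholm theory and transversality for the parametrized and for the $S^1$-invariant symplectic action. arXiv:0909.2588.
\bibitem{DIS} A. Daemi, N. Iida and C. Scaduto. Rank three instantons, representations and sutures. arXiv:2402.10448.
\bibitem{DME} A. Daemi and M. Miller Eismeier. Instantons and rational homology spheres. arXiv:2210.14071.
\bibitem{DS} A. Daemi and C. Scaduto. Equivariant aspects of singular instanton Floer homology. arXiv:1912.08982.
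\bibitem{DX} A. Daemi and Y. Xie. Sutured manifolds and polynomial invariants from higher rank bundles. arXiv:1701.00571.
\bibitem{Donaldson} S.~K. Donaldson. \emph{Floer homology groups in Yang--Mills theory}. Cambridge University Press, 2002.
\bibitem{DK} S.~K. Donaldson and P.~B. Kronheimer. \emph{The geometry of four-manifolds}. Oxford University Press, 1990.
\bibitem{Floer} A. Floer. An instanton-invariant for $3$-manifolds. \emph{Comm. Math. Phys.} 118 (1988), 215--240.
\bibitem{Froyshov} K.~A. Fr{\o}yshov. \emph{Compactness and gluing theory for monopoles}. Geom. Topol. Monogr. 15, 2008.
\bibitem{Herald} C.~M. Herald. Transversality for equivariant exact $1$-forms and gauge theory on $3$-manifolds. \emph{Adv. Math.} 200 (2006), 245--302.
\bibitem{KM-book} P.~B. Kronheimer and T.~S. Mrowka. \emph{Monopoles and three-manifolds}. Cambridge University Press, 2007.
\bibitem{KM-knot} P.~B. Kronheimer and T.~S. Mrowka. Knot homology groups from instantons. \emph{J. Topol.} 4 (2011), 835--918.
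\bibitem{KM-filt} P.~B. Kronheimer and T.~S. Mrowka. Filtrations on instanton homology. \emph{Quantum Topol.} 5 (2014), 61--97.
\bibitem{ME} M. Miller Eismeier. Equivariant instanton homology. arXiv:1907.01091.
\bibitem{MMR} J.~W. Morgan, T.~S. Mrowka and D. Ruberman. \emph{The $L^2$-moduli space and a vanishing theorem for Donaldson polynomial invariants}. International Press, 1994.
\bibitem{Rade} J. R{\aa}de. Decay estimates for Yang--Mills fields: two new proofs. In \emph{Global analysis in modern mathematics}, Publish or Perish, 1993.
\bibitem{Richardson} R.~W. Richardson. A rigidity theorem for subalgebras of Lie and associative algebras. \emph{Illinois J. Math.} 11 (1967), 92--110.
\bibitem{SS} P. Seidel and I. Smith. Localization for involutions in Floer cohomology. \emph{Geom. Funct. Anal.} 20 (2010), 1464--1501.
\bibitem{Wasserman} A.~G. Wasserman. Equivariant differential topology. \emph{Topology} 8 (1969), 127--150.
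\end{thebibliography}

\end{document}
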